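\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=magenta,citecolor=cyan]{hyperref}

\newcommand{\Bord}{\mathrm{Bord}}
\newcommand{\Free}{\mathrm{Free}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ori}{\mathrm{or}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bbB}{\mathbb{B}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calW}{\mathcal{W}}
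\newcommand{\frakg}{\mathfrak{g}}
\newcommand{\frakm}{\mathfrak{m}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\numberwithin{equation}{section}

\title[Unitary field theories on the bordism $(\infty,1)$-category]{Unitary field theories on the bordism $(\infty,1)$-category:\\Locality of deformations and rigidity in every dimension}
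\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the tangent complex of a unitary, or more generally semisimple, topological field theory, regarded as a functor on the bordism $(\infty,1)$-category.
In every dimension and for every tangential structure, it consists of characteristic classes with coefficients in the local operators.
We first prove an excision theorem for bordism categories and use it to suspend deformations along background spheres.
We deduce that the homotopy coherent refinements of such a theory with a unique vacuum are exactly its twists by invertible theories, and we determine which of them are dagger functors.
We then obtain Ocneanu rigidity in all dimensions: up to invertible theories, these field theories have no deformations, no continuous symmetries, and algebraic partition functions.
\end{abstract}

\maketitle
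\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Akasaka \cite{Aka26} has shown that the dagger Bergner, Joyal, and Rezk models present the univalent flagged dagger $(\infty,1)$-categories of \cite{Fer24}.
The example that motivated this notion is the bordism category, whose monoidal dagger functors are the unitary topological field theories.
The bordism $(\infty,1)$-category contains the classifying spaces of all diffeomorphism groups, so a functor on it produces characteristic classes of manifold bundles as well as numbers.
The aim of this paper is to determine such functors in terms of the ordinary field theories beneath them.

The answer rests on a locality principle.
One expects every deformation of a field theory to arise by adding the integral of a local operator to the action.
Atiyah's axioms only allow cuts along closed hypersurfaces, and they do not imply this principle (Remark~\ref{rem.sharp}).
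We prove that they do imply it for unitary theories, in all homotopical degrees at once.
We assume no extension of the theory to lower-dimensional manifolds, and we do not use the cobordism hypothesis.

\subsection*{Definitions}

Fix an integer $d\geq2$, a field $K$ of characteristic zero, and a space $B$ with a real vector bundle $\theta$ of rank $d$.
Let $\Bord$ be the $(\infty,1)$-category of closed $(d-1)$-manifolds and $d$-dimensional bordisms with $B$-structure.

A \emph{coefficient ring} is a connective $E_\infty$-algebra $R$ over $K$ such that every $\pi_nR$ is finite-dimensional and $\pi_0R$ is local with residue field $K$.
Examples are $K[t]/(t^r)$ with $|t|=0$ and $K[u]$ with $|u|=2$.
A \emph{field theory over $R$} is a symmetric monoidal functor from $\Bord$ to the $(\infty,1)$-category $\Free(R)$ of free $R$-modules of finite rank.
A field theory over $K$ is a TQFT in the sense of Atiyah, and we call it \emph{ordinary}.

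Let $Z$ be an ordinary field theory.
For $b\in B$, let $D_b$ be the unit disc in $\theta_b$.
The vector spaces $Z(\partial D_b)$ form the local system $\calO_Z$ of \emph{local operators} on $B$, and the vectors $Z(D_b)$ define the \emph{vacuum} $K\to\calO_Z$.
We call $Z$
\begin{itemize}
\item \emph{simple} if the vacuum is an isomorphism;
\item \emph{semisimple} if the linear category that it associates with each closed $(d-2)$-manifold is semisimple (Definition~\ref{def.semisimple}).
\end{itemize}

When we speak of unitarity, we take $K=\bbC$ and $B=BSO(d)\times Q$ for an arbitrary space $Q$.
A \emph{unitary} theory is one that is $C_2$-equivariant for orientation reversal and complex conjugation, and for which the resulting Hermitian form on each $Z(M)$ is positive definite \cite[Section~4]{FH21}.
It is then a dagger functor to Hilbert spaces.
Unitary theories are semisimple, and so are once-extended theories with values in semisimple categories (Lemma~\ref{lem.examples}).
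Every oriented unitary theory is a direct sum of simple ones \cite{Saw95}.

Write $\Def_Z(R)$ for the anima of field theories $Z'$ over $R$ with an equivalence $K\otimes_RZ'\simeq Z$.
The anima $\Def_Z(K\oplus K[n])$ form a spectrum $T_Z$, the \emph{tangent complex} of $Z$.
The group $\pi_1T_Z$ consists of the infinitesimal symmetries of $Z$, and $\pi_0T_Z$ of its first-order deformations.
The negative homotopy groups record the deformations that are visible only on the $(\infty,1)$-category.

\subsection*{The main theorems}

Let $\ori$ be the orientation local system of $\theta$.
The first result is the locality principle.

\begin{thmA}[Theorem~\ref{thm.tangent}]
Let $Z$ be a semisimple field theory, for instance a unitary one.
Then $\pi_jT_Z=0$ for $j\geq2$, and
\[
\pi_jT_Z\cong H^{d-j}(B;\calO_Z\otimes\ori)\qquad\text{for all }j\leq1.
\]
\end{thmA}

For simple theories this determines the entire deformation functor.
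Let $\one$ be the trivial field theory and let $MT\theta$ be the Thom spectrum of $-\theta$.
For a coefficient ring $R$, put $\frakm_n:=\pi_n\fib(R\to K)$ and $\frakg_R:=\fib(gl_1R\to gl_1K)$.

\begin{thmB}[Theorem~\ref{thm.classification}]
Let $Z$ be simple and semisimple.
For every coefficient ring $R$, tensoring with $Z$ gives an equivalence of anima
\[
\Map_{\Sp}(\tau_{\geq-1}MT\theta,\frakg_R)\simeq\Def_{\one}(R)\xrightarrow{\ \simeq\ }\Def_Z(R).
\]
In particular, $\pi_0\Def_Z(R)\cong\prod_{n\geq0}H^{d+n}(B;\frakm_n\otimes\ori)$.
\end{thmB}

Thus every homotopy coherent refinement of $Z$ is its product with a unique invertible theory.
On bundles of closed manifolds, the new invariants are exponentials of Miller--Morita--Mumford classes (Remark~\ref{rem.families}).
Taking homotopy fixed points classifies the refinements that are dagger functors.

\begin{thmC}[Theorem~\ref{thm.unitary}]
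Let $Z$ be simple and unitary, and let $R=\bbC\otimes_{\bbR}R_{\bbR}$ for a real coefficient ring with $\pi_0R_{\bbR}=\bbR$.
Tensoring with $Z$ identifies the anima of unitary refinements of $\one$ over $R$ with that of $Z$.
Its components correspond to sequences
\[
(ia_n+eb_n)_{n\geq1},\qquad a_n,b_n\in H^*(BO(d)\times Q;\pi_nR_{\bbR}),\quad|a_n|=d+n,\quad|b_n|=n,
\]
where $e$ is the Euler class and the terms $eb_n$ are omitted for odd $d$.
\end{thmC}

Discrete coefficient rings give results about ordinary field theories.

\begin{thmD}[Theorem~\ref{thm.rigidity}]
Let $Z$ be a simple semisimple field theory over $\bbC$.
\begin{enumerate}
\item Every deformation of $Z$ over a finite-dimensional local $\bbC$-algebra is a twist by an invertible theory.
\item There is a homomorphism $\chi:\pi_0MT\theta\to\bbC^\times$ such that $Z(W)/\chi[W]$ is an algebraic number for every closed $d$-manifold $W$.
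\item For every $M$, the group of monoidal automorphisms of $Z$ has finite image in $PGL(Z(M))$.
\end{enumerate}
\end{thmD}

For oriented theories of odd dimension, all the deformations in (1) are trivial and the numbers $Z(W)$ are themselves algebraic.

To prove Theorem~A, we equip manifolds with a background map to a space $X$ and study the tangent complex as a functor of $X$.
An excision theorem for bordism categories (Theorem~\ref{thm.excision}) lets us compare $X=S^k$ with $X=S^{k-1}$.
For semisimple $Z$, the difference is controlled by an ordinary affine group scheme, so it lies in a single degree (Proposition~\ref{prop.fiber}).
We may therefore take $k$ as large as we like.
For large $k$ the deformation problem is linear in a range, and Poincar\'e duality reduces it to discs.

The closest precedent for Theorems~A and~B is Teleman's classification of semisimple family field theories in dimension two \cite{Tel12}.
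On smooth surfaces with parametrized boundary, these are governed by classes $\exp(\sum a_n\kappa_n)$ with $a_n\in Z(S^1)$, in agreement with Theorem~A.
He works with cohomology classes and also treats nodal surfaces, which we do not.
His proof uses homological stability in large genus.
Ours uses no stability theorem, and it applies equally in odd dimensions.
The invertible case of Theorem~B is the theorem of Galatius, Madsen, Tillmann, and Weiss \cite{GMTW09}.
Theorem~D is a counterpart, for unextended theories of any dimension, of the rigidity and algebraicity theorems for fusion categories due to Ocneanu and to Etingof, Nikshych, and Ostrik \cite{ENO05}.

Related semisimplicity conditions, and their derivation from unitarity, appear in the work of Reutter and Schommer-Pries on stable diffeomorphism \cite{Reu23,RSP22}.
McNamara and Wang \cite{MW26} apply Tannakian reconstruction to bordism categories to recover a unitary theory from its partition function.
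For fully extended theories, a formula like Theorem~A is suggested by the infinitesimal cobordism hypothesis sketched in \cite[Section~3.5]{Lur09}, and descent in the background is the subject of \cite{GP20}.
The passage to highly connected backgrounds follows the idea of Goodwillie's derivative \cite{Goo90}.

\subsection*{Organization}

The remaining sections proceed in the following order.
\begin{itemize}
\item Section~\ref{sec.theories} recalls bordism categories and introduces semisimplicity and the tangent complex;
\item Section~\ref{sec.excision} proves excision and sets up the linear categories to which it is applied;
\item Section~\ref{sec.tangent} proves the suspension theorem, computes the stable range, and deduces Theorem~A;
\item Section~\ref{sec.classification} proves Theorems~B, C, and~D.
\end{itemize}

\subsection*{Notation}

The following conventions apply throughout.
\begin{itemize}
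\item Manifolds are compact and smooth, and they carry $B$-structures. The state spaces of an ordinary theory are ungraded vector spaces.
\item $\calD:=\Mod_K$ is the derived $(\infty,1)$-category of $K$, graded homologically, and $(-)^\vee$ denotes the dual.
\item $\Map$ denotes a mapping anima and $\hom$ a mapping complex in $\calD$.
\item $K[F]$ and $\widetilde K[F]$ are the chains and reduced chains on an anima $F$. Colimits, coends, and tensor products are derived.
\end{itemize}

\section{Semisimple field theories and their deformations}\label{sec.theories}

In this section, we list the properties of bordism categories that we need.
We then define semisimple theories and show that the tangent complex detects equivalences of deformation functors.

\subsection{Bordism categories}

A $B$-structure on a $(d-i)$-manifold $M$ is a bundle map $TM\oplus\bbR^i\to\theta$.
Let $\bbB$ be the bordism $(\infty,2)$-category whose objects are closed $(d-2)$-manifolds \cite{Lur09,CS19}.
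For $\Sigma\in\bbB$, put
\[
\Bord(\Sigma):=\Hom_{\bbB}(\emptyset,\Sigma),\qquad\text{so that}\qquad\Bord=\Bord(\emptyset).
\]
An object of $\Bord(\Sigma)$ is a $(d-1)$-manifold with boundary $\Sigma$.
A morphism $N\to N'$ is a $d$-manifold with boundary $N\cup(\Sigma\times[0,1])\cup N'$, with the product structure on the \emph{side} $\Sigma\times[0,1]$.
We use three standard properties.
\begin{itemize}
\item $\Bord(\Sigma)$ is the completion of a Segal anima whose $p$-simplices classify smooth bundles of strings of $p$ composable bordisms. Completion changes neither mapping anima nor classifying anima.
\item Every object of $\Bord$ is dualizable. Every $1$-morphism $N$ of $\bbB$ has a left adjoint and a right adjoint $N^R$, with units and counits obtained by bending $N\times[0,1]$.
\item $\Bord$ acts on $\Bord(\Sigma)$ by disjoint union, and composition with a fixed $1$-morphism is a functor of $\Bord$-modules.
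\end{itemize}

\begin{notation}
For a topological space $X$, let $\bbB_X$, $\Bord_X(\Sigma)$, and $\Bord_X$ be the corresponding categories for the structure $B\times X$.
Their manifolds carry an additional map to $X$.
We write $Z_X$ for the pullback of a field theory $Z$ along $\Bord_X\to\Bord$.
If $X$ is contractible, then $\bbB_X\to\bbB$ is an equivalence.
\end{notation}

\subsection{Semisimple field theories}

An ordinary field theory determines a linear category for every closed $(d-2)$-manifold.
These categories need not satisfy any gluing law.

\begin{definition}\label{def.semisimple}
Let $Z$ be an ordinary field theory and let $\Sigma\in\bbB$.
The $K$-linear category $C_Z(\Sigma)$ has the objects of $\Bord(\Sigma)$, and its space of morphisms from $N$ to $N'$ is $Z(N^R\circ N')$.
Identities and composition are induced by the units and counits of the adjunctions $N\dashv N^R$.
We call $Z$ \emph{semisimple} if the algebra
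\[
\bigoplus_{1\leq a,b\leq r}Z(N_a^R\circ N_b)
\]
is semisimple for every $\Sigma$ and all $N_1,\dots,N_r\in\Bord(\Sigma)$.
\end{definition}

\begin{lemma}\label{lem.examples}
An ordinary field theory $Z$ is semisimple in each of these cases:
\begin{enumerate}
\item $Z$ is unitary;
\item $Z$ extends to a symmetric monoidal functor from $\bbB$ to finite semisimple $K$-linear categories;
\item $Z=\one$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1)
Put $V_{ab}:=Z(N_a^R\circ N_b)$.
The manifolds defining $V_{bc}$ and $V_{cb}$ differ by orientation reversal, which gives an antilinear isomorphism $f\mapsto f^*$ from $V_{bc}$ to $V_{cb}$.
Composition $V_{bc}\otimes V_{ab}\to V_{ac}$ is induced by the following manifold: take the product of $\Sigma$ with a hexagon, and attach $N_a\times[0,1]$, $N_b\times[0,1]$, and $N_c\times[0,1]$ along alternate edges.
A reflection of the hexagon identifies its orientation reverse with the manifold inducing $V_{cb}\otimes V_{ac}\to V_{ab}$.
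Since $Z$ takes reversed bordisms to adjoint operators,
\[
\langle fg,h\rangle=\langle g,f^*h\rangle\qquad(f\in V_{bc},\ g\in V_{ab},\ h\in V_{ac}).
\]
Hence the left regular representation embeds $\bigoplus V_{ab}$ as a $*$-closed algebra of operators on a finite-dimensional Hilbert space.
Such an algebra is semisimple.

(2)
The extension preserves adjunctions, so $Z(N^R\circ N')=\Hom_{Z(\Sigma)}(Z(N),Z(N'))$ compatibly with composition.
The algebra in question is then the endomorphism algebra of $\bigoplus_aZ(N_a)$ in a semisimple category.

(3)
The algebra is a matrix algebra over $K$.
\end{proof}

We will apply semisimplicity in the following form.

\begin{lemma}\label{lem.wedderburn}
Let $\calM$ be a presentable stable $K$-linear $(\infty,1)$-category with a set $S$ of compact generators.
Suppose that, for every finite sum $x$ of objects of $S$, the complex $\hom(x,x)$ is a finite-dimensional semisimple algebra in degree zero.
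Call the indecomposable retracts of objects of $S$ \emph{irreducible}.
\begin{enumerate}
\item Every object of $S$ is a finite sum of irreducible objects, and $\hom(s,s')=0$ for inequivalent irreducible objects $s,s'$.
\item If $t\in\calM$ and $\hom(x,t)$ lies in degree zero for all $x\in S$, then $t$ is a direct sum of irreducible objects.
\end{enumerate}
\end{lemma}

\begin{proof}
(1)
Idempotents split in the homotopy category of $\calM$, so this follows from Wedderburn's theorem.
It also follows that $\End(s)$ is a division algebra for irreducible $s$.

(2)
For one irreducible $s$ in each equivalence class, choose a basis of $\hom(s,t)$ over $\End(s)$.
These bases define a morphism from a sum of irreducible objects to $t$.
It induces an equivalence on each $\hom(s,-)$, so it is an equivalence.
\end{proof}

\subsection{The tangent complex}

We check that $\Def_Z$ behaves as a deformation functor should.

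\begin{lemma}\label{lem.deformation}
Let $Z$ be an ordinary field theory and let $R$ be a coefficient ring.
\begin{enumerate}
\item If $R'=R\times_{K\oplus K[m]}K$ with $m\geq1$, then $\Def_Z(R')$ is the fiber of $\Def_Z(R)\to\Def_Z(K\oplus K[m])$.
\item $\Def_Z(R)\simeq\lim_n\Def_Z(\tau_{\leq n}R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to show that $\Free(-)$ preserves these limits.
The comparison functors are fully faithful, since the mapping anima in $\Free(R)$ are finite powers of $\Omega^\infty R$.
In (1), essential surjectivity holds because $GL_r(K)\to\pi_0GL_r(K\oplus K[m])$ is surjective.
In (2), it holds because the tower $\pi_0GL_r(\tau_{\leq n}R)$ is constant.
\end{proof}

By (1), the anima $\Def_Z(K\oplus K[n])$ for $n\geq0$ form an $\Omega$-spectrum $T_Z$.
Since $\Free(K\oplus K[0])$ is an ordinary category, $\pi_jT_Z=0$ for $j\geq2$.

\begin{corollary}\label{cor.detect}
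If a natural transformation $\Def_Z\to\Def_{Z'}$ induces an equivalence $T_Z\to T_{Z'}$, then it is an equivalence on every coefficient ring.
\end{corollary}

\begin{proof}
Each $\tau_{\leq n}R$ is obtained from $K$ by finitely many pullbacks of the form in Lemma~\ref{lem.deformation}~(1), by \cite[Proposition~1.1.11]{DAGX}.
Use induction on their number, and then Lemma~\ref{lem.deformation}~(2).
\end{proof}

\begin{notation}
Fix $Z$.
For a space $X$ and a subspace $Y$, put
\[
T(X):=T_{Z_X}\qquad\text{and}\qquad T(X,Y):=\fib(T(X)\to T(Y)).
\]
These spectra are contravariantly functorial and homotopy invariant.
\end{notation}

\section{Excision for bordism categories}\label{sec.excision}

In this section, we show that an open cover of the background by two sets gives a Beck--Chevalley square of bordism categories (Theorem~\ref{thm.excision}).
We then express $T(X,Y)$ through a linear category on which this square can be used.
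Semisimplicity is not needed here.

\subsection{Cutting bordisms}

Let $X=U_-\cup U_+$ be an open cover, put $U_0:=U_-\cap U_+$, and let $\Sigma\in\bbB_{U_0}$.
The inclusions induce functors
\[
\Bord_{U_0}(\Sigma)\xrightarrow{\ i_\pm\ }\Bord_{U_\pm}(\Sigma)\xrightarrow{\ j_\pm\ }\Bord_X(\Sigma),\qquad j_-i_-=j_+i_+.
\]
For a functor $i$, we write $i^*$ for restriction of presheaves and $i_!$ for its left adjoint.

\begin{fact}[{\cite[Theorem~6.2]{GRW14}}]\label{fact.flag}
Let $\calF_\bullet\to\calF_{-1}$ be an augmented semisimplicial space.
Suppose that each $\calF_p$ is the open subspace of the $(p+1)$-fold fiber power of $\calF_0$ over $\calF_{-1}$ consisting of the tuples with $(v_a,v_b)\in\calF_1$ for all $a<b$.
Suppose also that
\begin{enumerate}
\item $\calF_0\to\calF_{-1}$ has a local section through every point of $\calF_0$;
\item for every $f\in\calF_{-1}$ and all $v_1,\dots,v_r\in\calF_0$ over $f$, with $r\geq0$, there is a $v$ over $f$ such that $(v_a,v)\in\calF_1$ for all $a$.
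\end{enumerate}
Then $|\calF_\bullet|\to\calF_{-1}$ is a weak equivalence.
\end{fact}

\begin{theorem}[Excision]\label{thm.excision}
For every presheaf $G:\Bord_{U_+}(\Sigma)^{\mathrm{op}}\to\calD$, the Beck--Chevalley morphism
\[
i_{-!}\,i_+^*G\to j_-^*\,j_{+!}G
\]
is an equivalence.
\end{theorem}

\begin{proof}
Both sides preserve colimits, so we may take $G=K[\Map(-,N_+)]$ and evaluate at some $N_-\in\Bord_{U_-}(\Sigma)$.
The morphism is then obtained by applying $K[-]$ to the composition map
\begin{equation}\label{eq.composition}
\int^{N\in\Bord_{U_0}(\Sigma)}\Map(N_-,i_-N)\times\Map(i_+N,N_+)\to\Map(j_-N_-,j_+N_+).
\end{equation}
Its source is the realization of the semisimplicial anima whose $p$-simplices classify strings
\[
N_-\to N_0\to\dots\to N_p\to N_+
\]
in which the first bordism maps to $U_-$, the last to $U_+$, and all the other bordisms and the $N_a$ to $U_0$.
Forgetting the maps to $X$ makes \eqref{eq.composition} a morphism over $\Map_{\Bord(\Sigma)}(N_-,N_+)$.
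Since colimits of anima are universal, it suffices to compare the fibers over a bordism $W$.

The fiber of the target is the space $\calF_{-1}$ of maps $f:W\to X$ with the prescribed boundary values.
These send $N_\pm$ to $U_\pm$ and the side to $U_0$.

A \emph{cut} of $W$ is a compact neat hypersurface $N$, disjoint from $N_\pm$ and with $\partial N=\Sigma\times\{t\}$ for some $0<t<1$, together with a decomposition $W=W_{\leq N}\cup_NW_{\geq N}$ into bordisms $N_-\to N$ and $N\to N_+$.
We give the set of cuts the $C^\infty$-topology and write $N<N'$ if $W_{\leq N}\cap W_{\geq N'}=\emptyset$.
A cut is \emph{adapted} to $f$ if
\[
f(W_{\leq N})\subseteq U_-\qquad\text{and}\qquad f(W_{\geq N})\subseteq U_+.
\]
By isotopy extension, the fiber over $W$ of the anima of $p$-simplices is the space $\calF_p$ of tuples $(f,N_0<\dots<N_p)$ in which every $N_a$ is adapted to $f$.

We apply Fact~\ref{fact.flag}.
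The relation $<$ is open and transitive.
For a fixed cut, being adapted is an open condition on $f$, which gives (1).
For (2), let $N_1,\dots,N_r$ be adapted to $f$, and consider the compact sets
\[
C_-:=N_-\cup f^{-1}(X\setminus U_+)\cup\bigcup_aW_{\leq N_a},\qquad C_+:=N_+\cup f^{-1}(X\setminus U_-).
\]
They are disjoint, because $f(C_-)\subseteq U_-$ and $C_-\cap N_+=\emptyset$.
They meet the side in $\Sigma\times[0,t_0]$ and $\Sigma\times\{1\}$, respectively, for some $t_0<1$.
Choose $t\in(t_0,1)$.
A partition of unity gives a smooth function $\varphi:W\to\bbR$ which is negative on $C_-$, positive on $C_+$, and equal to $(x,s)\mapsto s-t$ on the side.
Let $c$ be a regular value of $\varphi$ close to zero.
Then $N:=\varphi^{-1}(c)$, with $W_{\leq N}:=\{\varphi\leq c\}$, is a cut adapted to $f$, and $N_a<N$ for all $a$.
\end{proof}

\subsection{Linearization}

By a \emph{tensor category} we mean a presentably symmetric monoidal stable $K$-linear $(\infty,1)$-category.
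\emph{Tensor functors} are $K$-linear, symmetric monoidal, and colimit-preserving.
Pushouts of tensor categories are relative tensor products.

\begin{fact}\label{fact.monadic}
Let $F:\calA\to\calE$ be a tensor functor with right adjoint $F^R$.
Suppose that both units are compact, that $\calA$ is generated by dualizable objects, and that their images generate $\calE$.
Then $F^R$ is conservative, preserves colimits, and satisfies the projection formula.
Hence $\calE\simeq\Mod_{F^R1}(\calA)$ by \cite[Proposition~5.29]{MNN17}.
By \cite[Theorem~4.8.4.6]{HA}, it follows that $\calM\otimes_{\calA}\calE\simeq\Mod_{F^R1}(\calM)$ for every presentable $\calA$-module $\calM$.
\end{fact}

\begin{construction}\label{con.linear}
Put $\calP_X(\Sigma):=\Fun(\Bord_X(\Sigma)^{\mathrm{op}},\calD)$ and $\calP_X:=\calP_X(\emptyset)$, and write $y(N):=K[\Map(-,N)]$.
Day convolution makes $\calP_X$ a tensor category and $\calP_X(\Sigma)$ a module over it.
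Tensor functors out of $\calP_X$ correspond to symmetric monoidal functors out of $\Bord_X$ \cite[Section~4.8.1]{HA}.

Thus $Z_X$ extends to a tensor functor $\calP_X\to\calD$, to which Fact~\ref{fact.monadic} applies.
Its right adjoint sends $K$ to the commutative algebra $E_X$ with $E_X(M)=Z(M)^\vee$.
For $Y\subseteq X$ and $\Sigma\in\bbB_Y$, define
\begin{align*}
\calG(X,Y)&:=\calP_X\otimes_{\calP_Y}\calD\simeq\Mod_{E_Y}(\calP_X),\\
\calC_Y(\Sigma)&:=\calP_Y(\Sigma)\otimes_{\calP_Y}\calD\simeq\Mod_{E_Y}(\calP_Y(\Sigma)).
\end{align*}
In either category, let $[N]$ be the image of $y(N)$.
These objects are compact generators, and $\hom([N],G)$ is the value $G(N)$ of the underlying presheaf of $G$.

The category $\calG(X,Y)$ is a tensor category, and $Z_X$ induces a tensor functor $\omega:\calG(X,Y)\to\calD$.
By construction,
\begin{equation}\label{eq.trivial}
[M]\simeq Z(M)\otimes1\quad\text{in }\calG(X,Y)\qquad\text{for }M\in\Bord_Y.
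\end{equation}
\end{construction}

\begin{lemma}\label{lem.homs}
In $\calC_Y(\Sigma)$, we have $\hom([N],[N'])\simeq Z(N^R\circ N')$, and composition agrees with that of $C_Z(\Sigma)$.
\end{lemma}

\begin{proof}
The functor $N\amalg-:\Bord_Y\to\Bord_Y(\Sigma)$ has the right adjoint $N^R\circ-$.
This adjunction extends to a colimit-preserving adjunction $\calP_Y\rightleftarrows\calP_Y(\Sigma)$.
It is $\calP_Y$-linear, since the objects of $\Bord_Y$ are dualizable.
Its base change along $\calP_Y\to\calD$ is an adjunction with left adjoint $V\mapsto V\otimes[N]$.
The right adjoint, which is $\hom([N],-)$, therefore sends $[N']$ to $Z(N^R\circ N')$.
The evaluation morphism is the image of the counit $N\circ N^R\circ N'\to N'$, and this determines composition.
\end{proof}

For a tensor category $\calG$ with a tensor functor $\omega:\calG\to\calD$, let $\Def_{\calG}(R)$ be the anima of lifts of $\omega$ along $\Mod_R\to\calD$.
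When the anima $\Def_{\calG}(K\oplus K[n])$ form an $\Omega$-spectrum, we call it $T_{\calG}$.

\begin{lemma}\label{lem.tangents}
The spectra $T_{\calG}$ have these properties.
\begin{enumerate}
\item $T_{\calD}=0$, and $\calG\mapsto T_{\calG}$ takes pushouts to pullbacks.
\item $T_{\calP_X}\simeq T(X)$ and $T_{\calG(X,Y)}\simeq T(X,Y)$.
\item If $A$ is an augmented $E_\infty$-algebra over $K$, then $T_{\Mod_A}\simeq(K\otimes_AL_{A/K})^\vee$, where $L_{A/K}$ is the cotangent complex.
\end{enumerate}
\end{lemma}

\begin{proof}
(1)
The tensor category $\calD$ is initial, and mapping anima take pushouts to pullbacks.

(2)
The values of a lift of $Z_X$ to $\Mod_R$ are dualizable, hence perfect, and their base changes to $K$ lie in degree zero.
By Nakayama's lemma they are free of finite rank.
This gives the first equivalence, and (1) gives the second.

(3)
Tensor functors $\Mod_A\to\Mod_R$ correspond to morphisms of $K$-algebras $A\to R$ \cite[Corollary~4.8.5.21]{HA}.
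Now apply the defining property of the cotangent complex.
\end{proof}

\section{Calculating the tangent complex}\label{sec.tangent}

In this section, $Z$ is a semisimple field theory.
We first show that $T_Z$ can be read off from $T(S^k,*)$ for any $k$ (Theorem~\ref{thm.suspension}).
We then compute $T(S^k,*)$ in a range that grows with $k$ and obtain Theorem~A.

\subsection{The suspension theorem}

Let $k\geq1$ and $X=S^k$.
Let $U_\pm$ be the complements of the two poles, and choose the base point $*$ on the equator.
Then $U_\pm$ are contractible and $U_0\simeq S^{k-1}$.
Put
\[
\calG:=\calG(S^k,U_+),\qquad\calG':=\calG(U_-,U_0),\qquad A:=\hom_{\calG}(1,1).
\]
The inclusion of pairs gives a tensor functor $\calG'\to\calG$, and $\omega$ makes $A$ an augmented $E_\infty$-algebra.

Every map to $U_-$ is homotopic to the constant map at $*$.
Hence every object of $\Bord_{U_-}$ is equivalent to one from $\Bord_{U_0}$, and \eqref{eq.trivial} gives
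\begin{equation}\label{eq.lower}
[M]\simeq Z(M)\otimes1\quad\text{in }\calG'\text{ and in }\calG\qquad\text{for }M\in\Bord_{U_-}.
\end{equation}

\begin{lemma}\label{lem.affine}
The functor $\calG'\to\calG$ identifies with the canonical tensor functor $\Mod_A\to\calG$.
\end{lemma}

\begin{proof}
By \eqref{eq.lower}, the unit generates $\calG'$.
Fact~\ref{fact.monadic}, applied to $\calD\to\calG'$, gives $\calG'\simeq\Mod_{A'}$ with $A':=\hom_{\calG'}(1,1)$.
We have $E_{U_0}=i_+^*E_{U_+}$, and the map on endomorphisms of the units is the Beck--Chevalley morphism
\[
A'=(i_{-!}\,i_+^*E_{U_+})(\emptyset)\to(j_-^*\,j_{+!}E_{U_+})(\emptyset)=A.
\]
It is an equivalence by Theorem~\ref{thm.excision} for $\Sigma=\emptyset$.
\end{proof}

The next proposition is the one place where the semisimplicity of $Z$ is used.

\begin{proposition}\label{prop.splitting}
For every $P\in\Bord_{S^k}$, there is a decomposition $[P]\simeq t'\oplus t''$ in $\calG$ such that $t'$ is a retract of a finite sum of copies of $1$ and $\hom(1,t'')=0$.
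\end{proposition}

\begin{proof}
The preimages in $P$ of the two poles are disjoint compact sets.
Cut $P$ along a regular level set $\Sigma$ of a smooth function that separates them.
This writes $P\simeq P_-\circ P_+$, where
\[
\Sigma\in\bbB_{U_0},\qquad P_+:\emptyset\to\Sigma\ \text{ in }\bbB_{U_+},\qquad P_-:\Sigma\to\emptyset\ \text{ in }\bbB_{U_-}.
\]
Let $N_-\in\Bord_{U_-}(\Sigma)$ be the left adjoint of $P_-$.

The functor $N\mapsto P_-\circ N$ from $\Bord_{U_+}(\Sigma)$ to $\Bord_{S^k}$ is $\Bord_{U_+}$-linear.
It extends to a $\calP_{U_+}$-linear colimit-preserving functor $\calP_{U_+}(\Sigma)\to\calP_{S^k}$.
Passing to $E_{U_+}$-modules gives a functor
\[
\Phi:\calC_{U_+}(\Sigma)\to\calG,\qquad\Phi[N]\simeq[P_-\circ N],
\]
which is given by the previous functor on underlying presheaves.
The adjunction gives $\Map(\emptyset,P_-\circ N)\simeq\Map(j_-N_-,j_+N)$, naturally in $N$.
Extending by colimits and applying Theorem~\ref{thm.excision}, we obtain
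\begin{equation}\label{eq.phi}
\hom(1,\Phi G)\simeq(j_{+!}G)(j_-N_-)\simeq(i_{-!}\,i_+^*G)(N_-)\qquad\text{for }G\in\calC_{U_+}(\Sigma).
\end{equation}

Since $Z$ is semisimple, Lemmas~\ref{lem.homs} and~\ref{lem.wedderburn} show that $[P_+]$ is a finite sum of irreducible objects.
Write $[P_+]\simeq G'\oplus G''$, where $G'$ collects those irreducible summands that are retracts of $[i_+N]$ for some $N\in\Bord_{U_0}(\Sigma)$, and $G''$ collects the others.
Put $t':=\Phi G'$ and $t'':=\Phi G''$.

For $N\in\Bord_{U_0}(\Sigma)$, the closed manifold $P_-\circ N$ maps to $U_-$.
So $\Phi[i_+N]$ is a finite sum of copies of $1$ by \eqref{eq.lower}, and $t'$ has the stated form.
For the same $N$, we have $G''(i_+N)=\hom([i_+N],G'')=0$.
Thus $i_+^*G''=0$, and \eqref{eq.phi} gives $\hom(1,t'')=0$.
\end{proof}

\begin{proposition}\label{prop.fiber}
Put $\calT:=\calG\otimes_{\calG'}\calD$, and let $\omega:\calT\to\calD$ be the induced tensor functor.
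\begin{enumerate}
\item The images of the objects $[P]$ in $\calT$ satisfy the hypothesis of Lemma~\ref{lem.wedderburn}.
\item $\pi_jT_{\calT}=0$ for $j\neq1$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1)
By Lemma~\ref{lem.affine}, $\calT$ is the base change of $\calG$ along $A\to K$.
The images of the $[P]$ are therefore compact generators, and
\[
\hom_{\calT}(1,K\otimes_At)\simeq K\otimes_A\hom_{\calG}(1,t)\qquad\text{for }t\in\calG.
\]
In particular $\hom_{\calT}(1,1)=K$.
Let $x$ be a finite sum of generators.
Then $x^\vee\otimes x$ is also such a sum, so Proposition~\ref{prop.splitting} gives
\[
x^\vee\otimes x\simeq1^{\oplus r}\oplus t''\qquad\text{with}\qquad\hom_{\calT}(1,t'')=0.
\]
Hence $\hom(x,x)\simeq K^r$ lies in degree zero, and every nonzero morphism $1\to x^\vee\otimes x$ has a retraction.
By duality, this means that for every nonzero $f\in\End(x)$ there is a $g\in\End(x)$ with $\tr(gf)=1$.

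We finish with the trace argument of Jannsen \cite{Jan92}.
If $f$ lies in the Jacobson radical of $\End(x)$, then $gf$ is nilpotent for all $g$.
Since $\omega(x)$ is a finite-dimensional vector space, $\tr(gf)=\tr(\omega(gf))=0$ for all $g$.
Therefore $f=0$, and $\End(x)$ is semisimple.

(2)
Let $\omega^R$ be the right adjoint of $\omega$.
By Fact~\ref{fact.monadic},
\[
\calD\otimes_{\calT}\calD\simeq\Mod_H,\qquad\text{where }H:=\omega(\omega^RK).
\]
Lemma~\ref{lem.tangents} then gives $\Omega T_{\calT}\simeq(K\otimes_HL_{H/K})^\vee$.

For each generator $x$, the complex $\hom(x,\omega^RK)=\omega(x)^\vee$ lies in degree zero.
By (1) and Lemma~\ref{lem.wedderburn}~(2), $\omega^RK$ is a direct sum of retracts of generators.
Hence $H$ lies in degree zero.
It corepresents the group of tensor automorphisms of $\omega$, so it is an ordinary commutative Hopf algebra.
Such a Hopf algebra is a filtered union of finitely generated ones, and these are smooth in characteristic zero by Cartier's theorem \cite[Sections~3.3 and~11.4]{Wat79}.
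Thus $L_{H/K}$ is a flat $H$-module in degree zero, and $\Omega T_{\calT}$ lies in degree zero.
\end{proof}

\begin{theorem}[Suspension]\label{thm.suspension}
Let $k\geq1$.
\begin{enumerate}
\item The map $T(S^k,*)\simeq T_{\calG}\to T_{\Mod_A}$ is an isomorphism on $\pi_j$ for $j\leq0$.
\item For $j\leq1$, there is an isomorphism $\pi_{j-k}T(S^k,*)\cong\pi_jT_Z$, constructed only from the functoriality of $T(X)$ in $X$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1)
By Lemmas~\ref{lem.tangents} and~\ref{lem.affine}, this is the restriction map $T(S^k,U_+)\to T(U_-,U_0)$, and its fiber is $T_{\calT}$.
Apply Proposition~\ref{prop.fiber}~(2).

(2)
The composite $T(U_-)\to T(U_0)\to T(*)$ is an equivalence, so $T(U_-,U_0)\simeq\Omega T(S^{k-1},*)$.
Thus (1) gives $\pi_{j-1}T(S^k,*)\cong\pi_jT(S^{k-1},*)$ for $j\leq1$.
By induction, $\pi_{j-k}T(S^k,*)\cong\pi_jT(S^0,*)$ for $j\leq1$.

Finally, $\Bord_{S^0}\simeq\Bord\times\Bord$ is the coproduct of two copies of $\Bord$ among symmetric monoidal $(\infty,1)$-categories.
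Restriction to the second point of $S^0$ is therefore an equivalence $T(S^0,*)\simeq T_Z$.
\end{proof}

\subsection{The stable range}

We describe $A$ through mapping spaces and then linearize them.

\begin{notation}
Let $\calW:=\Bord_{\emptyset/}$, with projection $\partial:\calW\to\Bord$.
Its objects are $d$-manifolds with boundary.
By isotopy extension, $\Map_{\calW}(W',W)$ is the anima of embeddings of $W'$ in the interior of $W$, together with a homotopy between the two $B$-structures on $W'$.
Collapse maps make $W\mapsto W/\partial W$ contravariant, where $W/\emptyset:=W_+$.
So we have covariant functors on $\calW$,
\[
F_k(W):=\Map_*(W/\partial W,S^k)\qquad\text{and}\qquad C(W):=C^*(W,\partial W;K).
\]
For a functor $G:\calW\to\calD$, put
\[
\langle G\rangle:=\int^{W\in\calW}G(W)\otimes Z(\partial W)^\vee.
\]
The dual $\langle G\rangle^\vee$ is the complex $\hom(G,Z\partial)$ of natural transformations.
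If all values of $G$ are $n$-connective, then so is $\langle G\rangle$.
\end{notation}

\begin{lemma}\label{lem.ideal}
The augmentation ideal $I$ of $A$ is equivalent to $\langle\widetilde K[F_k]\rangle$.
\end{lemma}

\begin{proof}
Replace $U_+$ by $*$, and let $j:\Bord\to\Bord_{S^k}$ equip manifolds with the constant map.
Construction~\ref{con.linear} gives
\[
A\simeq\int^{M\in\Bord}K[\Map(\emptyset,jM)]\otimes Z(M)^\vee.
\]
The fiber of $\Map(\emptyset,jM)\to\Map(\emptyset,M)$ over $W$ is $F_k(W)$.
Thus $\Map(\emptyset,j(-))$ is the left Kan extension of $F_k$ along the left fibration $\partial$, and $A\simeq\langle K[F_k]\rangle$.
The augmentation forgets the map to $S^k$, so it is induced by $F_k\to*$.
Its target is $\langle K\rangle\simeq Z(\emptyset)^\vee=K$, because $\emptyset$ is initial in $\calW$.
\end{proof}

\begin{lemma}\label{lem.range}
Suppose that $c:=k-d\geq2$, and put $L:=K\otimes_AL_{A/K}$.
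There are morphisms
\[
L\longleftarrow I\longrightarrow\langle C[k]\rangle
\]
which are isomorphisms on $\pi_m$ for $m\leq2c-3$.
The first is induced by the universal derivation.
The second is induced by a natural transformation $\widetilde K[F_k]\to C[k]$ that does not depend on $Z$.
\end{lemma}

\begin{proof}
Since $W/\partial W$ is a finite complex of dimension at most $d$, the anima $F_k(W)$ is $(c-1)$-connected.
Hence $I$ is $c$-connective.
As $I$ is the cofiber of $K\to A$, the map $A\otimes I\to L_{A/K}$ has $2c$-connective fiber by \cite[Theorem~7.4.3.1]{HA}.
Base change along $A\to K$ shows the same for $I\to L$.

Next consider the natural map of spectra
\[
\Sigma^\infty F_k(W)\to\operatorname{map}(\Sigma^\infty(W/\partial W),\Sigma^\infty S^k).
\]
By Freudenthal's theorem, $\pi_mF_k(W)$ maps isomorphically to $\pi_m$ of the source for $m\leq2c-2$.
It maps isomorphically to $\pi_m$ of the target for $m\leq2k-2-d$, which includes the previous range.
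The cofiber is therefore $(2c-1)$-connective.
Tensoring with $K$ gives $\widetilde K[F_k]\to C[k]$ with $(2c-1)$-connective cofiber, and $\langle-\rangle$ preserves this bound.
\end{proof}

\begin{lemma}\label{lem.duality}
The functor $C$ is the left Kan extension of its restriction along $D:B\to\calW$, $b\mapsto D_b$.
Consequently, restriction to discs is an equivalence
\[
\langle C[k]\rangle^\vee\simeq C^*(B;\calO_Z\otimes\ori)[d-k].
\]
\end{lemma}

\begin{proof}
Evaluation at the center identifies the space of embeddings of a disc in the interior of $W$ with the frame bundle of $W$, up to homotopy.
So $\Map_{\calW}(D_b,W)$ is the homotopy fiber of the structure map $W\to B$ over $b$.
The anima of pairs $(b,D_b\to W)$ is therefore equivalent to the interior of $W$, with a point $x$ corresponding to a small disc around $x$.
The comparison map from the Kan extension to $C(W)$ becomes
\[
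\colim_{x\in W\setminus\partial W}C^*(W,W\setminus x;K)\to C^*(W,\partial W;K).
\]
This is the Poincar\'e--Lefschetz duality equivalence.

It follows that $\hom(C,Z\partial)\simeq\lim_{b\in B}\hom(C(D_b),Z(\partial D_b))$.
Since $C(D_b)\simeq(K\otimes\ori_b)[-d]$, this gives the stated formula.
\end{proof}

\begin{theorem}[Locality of deformations]\label{thm.tangent}
For every semisimple $Z$ and every $j\leq1$, there is an isomorphism
\[
\pi_jT_Z\cong H^{d-j}(B;\calO_Z\otimes\ori).
\]
These isomorphisms can be chosen so that the map $T_{\one}\to T_Z$ given by $J\mapsto J\otimes Z$ corresponds to the map induced by the vacuum $K\to\calO_Z$.
\end{theorem}

\begin{proof}
Take $k:=2d+3-j$, so that $k-j=2c-3$ for $c=k-d$.
Then
\[
\pi_jT_Z\cong\pi_{j-k}T(S^k,*)\cong\pi_{j-k}L^\vee\cong\pi_{j-k}I^\vee\cong\pi_{j-k}\langle C[k]\rangle^\vee\cong H^{d-j}(B;\calO_Z\otimes\ori).
\]
The first two isomorphisms come from Theorem~\ref{thm.suspension} and Lemma~\ref{lem.tangents}~(3).
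The next two come from Lemma~\ref{lem.range}, and the last from Lemma~\ref{lem.duality}.

We compare this chain with the one for $\one$.
The maps $J\mapsto J\otimes Z_X$ are natural in $X$, so they commute with the first isomorphism.
The second and third isomorphisms compose to the map induced by
\begin{equation}\label{eq.evaluation}
T(S^k,*)\to I^\vee=\hom(\widetilde K[F_k],Z\partial),
\end{equation}
which has the following description.
A point of the $n$-th anima of $T(S^k,*)$ is a deformation $Z'$ of $Z_{S^k}$ over $K\oplus K[n]$, trivialized over the base point.
The induced homomorphism $A\to K\oplus K[n]$ is adjoint to the natural transformation
\[
F_k(W)\to\Omega^\infty\big((K\oplus K[n])\otimes Z(\partial W)\big),\qquad f\mapsto Z'(W,f),
\]
and \eqref{eq.evaluation} takes its $K[n]$-component.

For $Z'=J\otimes Z_{S^k}$, this transformation is $f\mapsto J(W,f)\otimes Z(W)$.
Under \eqref{eq.evaluation}, tensoring with $Z$ therefore corresponds to postcomposition with the transformation $K\to Z\partial$ given by the vectors $Z(W)$.
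The last two isomorphisms are given by precomposition and restriction, so they commute with this operation.
On discs, $K\to Z\partial$ is the vacuum.
\end{proof}

\begin{remark}\label{rem.sharp}
The theorem fails for general ordinary theories.
Take the oriented two-dimensional theory of the Frobenius algebra $K[x,y]/(x^2,y^2)$, whose trace is the coefficient of $xy$.
The automorphisms $(x,y)\mapsto(\lambda x,\lambda^{-1}y)$ show that $\pi_1T_Z\neq0$, whereas $H^1(BSO(2);\calO_Z)=0$.
\end{remark}

\section{Classification and rigidity}\label{sec.classification}

In this section, we pass from the tangent complex to arbitrary coefficient rings.
We then treat dagger functors and draw the consequences for ordinary field theories.

\subsection{Homotopy coherent refinements}

For a simple theory, Theorem~\ref{thm.tangent} reduces everything to the invertible case.

\begin{theorem}\label{thm.classification}
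Let $Z$ be simple and semisimple, and let $R$ be a coefficient ring.
\begin{enumerate}
\item The map $\Def_{\one}(R)\to\Def_Z(R)$, $J\mapsto J\otimes Z$, is an equivalence.
\item $\Def_{\one}(R)\simeq\Map_{\Sp}(\tau_{\geq-1}MT\theta,\frakg_R)$.
\item For $i\geq0$, we have $\pi_i\Def_Z(R)\cong\prod_{n\geq\max(0,i-1)}H^{d+n-i}(B;\frakm_n\otimes\ori)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1)
The vacuum is an isomorphism, so $T_{\one}\to T_Z$ is an isomorphism on $\pi_j$ for $j\leq1$ by Theorem~\ref{thm.tangent}.
The higher homotopy groups of both spectra vanish.
Apply Corollary~\ref{cor.detect}.

(2)
A deformation of $\one$ has values of rank one.
It inverts every morphism, because $\pi_0R$ is local.
It is thus a map of infinite loop spaces $|\Bord|\to BGL_1(R)$, together with a nullhomotopy of the composite to $BGL_1(K)$.
By \cite{GMTW09}, we have $|\Bord|\simeq\Omega^\infty\Sigma MT\theta$, and this is an equivalence of infinite loop spaces \cite{Ngu17,SP24}.
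Hence $\Def_{\one}(R)\simeq\Map_{\Sp}(\tau_{\geq0}\Sigma MT\theta,\Sigma\frakg_R)$.

(3)
We have $\pi_n\frakg_R\cong\frakm_n$, using the logarithm when $n=0$.
In particular, $\frakg_R$ is a rational spectrum, so
\[
\pi_i\Map_{\Sp}(\tau_{\geq-1}MT\theta,\frakg_R)\cong\prod_{n\geq\max(0,i-1)}\Hom(\pi_{n-i}MT\theta,\frakm_n).
\]
The Thom isomorphism identifies $\pi_mMT\theta\otimes\bbQ$ with $H_{d+m}(B;\bbQ\otimes\ori)$.
\end{proof}

\begin{remark}\label{rem.families}
Let $R=K[u]$ with $|u|=2$.
A refinement of $Z$ is then classified by elements $c_n\in H^{d+2n}(B;K\otimes\ori)$ for $n\geq1$.
Let $E\to S$ be a bundle of closed manifolds with connected base and fiber $W$.
On endomorphisms of $\emptyset$, the equivalence of \cite{GMTW09} induces the Pontryagin--Thom map.
The refinement therefore assigns to $E$ the class
\[
Z(W)\exp\Big(\sum_{n\geq1}\kappa_{c_n}(E)\,u^n\Big)\in\prod_{n\geq0}H^{2n}(S;K)\,u^n,
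\]
where $\kappa_c(E)$ is the integral of $c$ along the fibers.
So no refinement of $Z$ distinguishes two bundles over $S$ with the same fiber and the same Miller--Morita--Mumford classes.
\end{remark}

\subsection{Dagger functors}

Let $K=\bbC$ and $B=BSO(d)\times Q$.
Let $R_{\bbR}$ be a coefficient ring over $\bbR$ with $\pi_0R_{\bbR}=\bbR$, and put $R:=\bbC\otimes_{\bbR}R_{\bbR}$.
The group $C_2$ acts on $\Free(R)$ by conjugation.
It acts on $\Bord$ by orientation reversal, that is, through the deck transformation $\sigma$ of $B\to BO(d)\times Q$.

\begin{definition}
A \emph{unitary field theory over $R$} is a $C_2$-equivariant symmetric monoidal functor $Z':\Bord\to\Free(R)$ whose reduction $\bbC\otimes_RZ'$ is unitary.
A \emph{unitary refinement} of an ordinary unitary theory $Z$ is such a functor together with an equivariant identification of its reduction with $Z$.
\end{definition}

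\begin{remark}
This definition spells out a monoidal dagger functor in the language of \cite{Fer24,Aka26}.
The conjugate dual makes $\Free(R)$ anti-involutive.
The Hermitian structures that are positive definite on $\pi_0$ form a full subanima of its Hermitian anima, and every object admits one.
They make $\Free(R)$ a univalent flagged dagger $(\infty,1)$-category.
Since this flag is fully faithful, preserving flags is a property of a functor of anti-involutive categories.
For $\Bord$, flagged by its closed manifolds, the property is the positivity required above.
\end{remark}

\begin{theorem}\label{thm.unitary}
Let $Z$ be a simple unitary field theory.
\begin{enumerate}
\item Tensoring with $Z$ is an equivalence from the anima of unitary refinements of $\one$ over $R$ to that of $Z$.
\item The components of this anima correspond to sequences $(ia_n+eb_n)_{n\geq1}$, where
\[
a_n\in H^{d+n}(BO(d)\times Q;\pi_nR_{\bbR}),\qquad b_n\in H^{n}(BO(d)\times Q;\pi_nR_{\bbR}),
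\]
and the terms $eb_n$ are omitted if $d$ is odd.
\end{enumerate}
\end{theorem}

\begin{proof}
(1)
Positivity is a condition on the reduction, and homotopy fixed points commute with fibers.
The anima of unitary refinements of $Z$ is therefore $\Def_Z(R)^{hC_2}$.
The tensor product of field theories is equivariant and $Z$ is a homotopy fixed point, so $J\mapsto J\otimes Z$ is equivariant.
It is an equivalence by Lemma~\ref{lem.examples}~(1) and Theorem~\ref{thm.classification}~(1).
Hence it induces an equivalence on homotopy fixed points.

(2)
By Theorem~\ref{thm.classification}~(2), $\Def_{\one}(R)$ is an infinite loop space with rational homotopy groups.
Thus $\pi_0$ of its homotopy fixed points is the group of invariants in
\[
\prod_{n\geq1}H^{d+n}(B;\pi_nR\otimes\ori).
\]
The local system $\ori$ is trivial on $B$, and $\sigma$ changes the sign of its trivialization.
So the involution on $H^{d+n}(B;\pi_nR)$ is $c\mapsto-\sigma^*\bar c$.
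Write $c=a+eb$ with $a,b$ pulled back from $BO(d)\times Q$, where the second term is absent for odd $d$.
This expression is unique, and $\sigma^*c=a-eb$.
Therefore $c$ is invariant exactly when $a$ is purely imaginary and $b$ is real.
\end{proof}

\subsection{Rigidity of ordinary field theories}

We apply Theorem~\ref{thm.classification} to discrete coefficient rings, in particular to the dual numbers $\bbC[\varepsilon]$.
For a closed $d$-manifold $W$, we now write $[W]$ for its class in $\pi_0MT\theta$.

\begin{theorem}\label{thm.rigidity}
Let $Z$ be a simple semisimple field theory over $\bbC$.
\begin{enumerate}
\item Let $R$ be a finite-dimensional local $\bbC$-algebra with maximal ideal $\frakm$. The isomorphism classes of deformations of $Z$ over $R$ are the twists by the invertible theories indexed by $H^d(B;\frakm\otimes\ori)$.
\item There is a homomorphism $\chi:\pi_0MT\theta\to\bbC^\times$ such that $Z(W)/\chi[W]\in\overline{\bbQ}$ for every closed $W$.
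\item For every $M\in\Bord$, the group of monoidal automorphisms of $Z$ has finite image in $PGL(Z(M))$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1)
This is Theorem~\ref{thm.classification} for discrete $R$.

(2)
Let $\delta$ be any derivation of the abstract field $\bbC$.
Base change of $Z$ along the ring homomorphism $z\mapsto z+\delta(z)\varepsilon$ is a deformation of $Z$ over $\bbC[\varepsilon]$.
By Theorem~\ref{thm.classification}, there is a homomorphism $c_\delta:\pi_0MT\theta\to\bbC$ such that
\[
\delta(Z(W))=c_\delta[W]\cdot Z(W)\qquad\text{for all closed }W.
\]
Suppose that $\sum_an_a[W_a]=0$ for integers $n_a$ and closed manifolds with $Z(W_a)\neq0$.
Then every derivation annihilates $\prod_aZ(W_a)^{n_a}$.
This product is algebraic, since every transcendental number is sent to $1$ by some derivation.

Consequently, $[W]\mapsto Z(W)$ defines a homomorphism to $\bbC^\times/\overline{\bbQ}{}^\times$ on the subgroup generated by the classes $[W]$ with $Z(W)\neq0$.
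It extends to $\pi_0MT\theta$ because its target is divisible.
The quotient map $\bbC^\times\to\bbC^\times/\overline{\bbQ}{}^\times$ splits because $\overline{\bbQ}{}^\times$ is divisible.
Composing with a splitting gives $\chi$.

(3)
The monoidal automorphisms of $Z$ form a closed subgroup scheme $G$ of $\prod_MGL(Z(M))$, where $M$ runs over the equivalence classes of objects.
Its Lie algebra is $\pi_1\Def_Z(\bbC[\varepsilon])$.
By Theorem~\ref{thm.classification}~(1), every element of $\Lie G$ comes from an automorphism of the trivial theory, so it acts on each $Z(M)$ by a scalar.

The group $G$ is the cofiltered limit of its images $G_\alpha$ in the finite subproducts.
In characteristic zero, the transition maps are surjective on Lie algebras.
These Lie algebras are finite-dimensional, so each $\Lie G\to\Lie G_\alpha$ is surjective.
The image of $G$ in $PGL(Z(M))$ is therefore an algebraic group with zero Lie algebra, and hence finite.
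\end{proof}

\begin{corollary}
Let $W$ be a closed manifold whose class in $\pi_0MT\theta$ is torsion.
This holds for every $W$ if $B=BSO(d)$ and $d$ is odd.
\begin{enumerate}
\item $Z(W)$ is algebraic for every simple semisimple theory $Z$ over $\bbC$.
\item If $(Z_s)$ is a family of such theories indexed by a connected space and $s\mapsto Z_s(W)$ is continuous, then this function is constant.
\end{enumerate}
\end{corollary}

\begin{proof}
For odd $d$, we have $H_d(BSO(d);\bbQ)=0$, so every class is torsion.
If $[W]$ is torsion, then $\chi[W]$ is a root of unity, and Theorem~\ref{thm.rigidity}~(2) gives (1).
A connected subset of $\overline{\bbQ}\subseteq\bbC$ has at most one point, which gives (2).
\end{proof}

\end{document}
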